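\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{fact}[thm]{Fact}

\newcommand{\Hy}{\mathbf{H}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}

\title{Stable degeneration in hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the density theorem for Kleinian groups and Sullivan's
structural stability theorem fail in every dimension $n\ge 4$, even for
groups that have convex cocompact representations in that dimension.
In fact, the geometrically infinite discrete faithful representations of
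such a group can fill an open subset of the representation variety.
We also find word-hyperbolic groups that are Kleinian in dimension four
but are not geometrically finite in any dimension below a prescribed bound.
\end{abstract}

\noindent{\bf AMS Classification:} 30F40, 22E40; 20F67, 57M50

\noindent{\bf Keywords:} Hyperbolic manifold, density conjecture,
structural stability, representation variety

\section{Introduction}

A {\it Kleinian group} is a discrete group of isometries of the real
hyperbolic space $\Hy^n$. A finitely generated Kleinian group is
{\it convex cocompact} if its convex core is compact. It is
{\it geometrically finite} if the unit neighborhood of the convex core has
finite volume, and {\it geometrically infinite} otherwise.

For $n=3$, two theorems describe how the geometrically finite groups sit in
the representation variety. The {\it density theorem} says that every
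finitely generated Kleinian group is an algebraic limit of geometrically
finite ones. It was conjectured by Bers, Sullivan and Thurston, and its proof
was completed by Namazi--Souto~\cite{NS} and Ohshika~\cite{Ohs}.
Sullivan's {\it stability theorem}~\cite{Sul} says that a finitely generated,
torsion-free, nonelementary group is convex cocompact if it is not locally
rigid and is {\it structurally stable}, that is, all representations near the
inclusion are faithful.

In this paper we decide whether the two theorems hold for $n\ge 4$
(see~\cite[section 11]{Kap} for the deformation theory in these dimensions
and the stability question). Neither of them does.

\begin{thm}\label{main}
For every $n\ge 4$ there exist a torsion-free word-hyperbolic group $\pi$ and
discrete faithful representations $\rho$, $\rho'$ of $\pi$ into the group of
orientation-preserving isometries of $\Hy^n$ such that

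{\rm(1)} $\rho'(\pi)$ is convex cocompact;

{\rm(2)} $\rho(\pi)$ is Zariski dense and has no parabolic elements, and
$\rho$ is not locally rigid;

{\rm(3)} $\rho$ has a neighborhood in $\Hom(\pi,\Isom(\Hy^n))$ in which every
representation is discrete, faithful and geometrically infinite.
\end{thm}

\begin{cor}\label{cor}
For every $n\ge 4$ there is a Kleinian group in $\Isom(\Hy^n)$, isomorphic to
a convex cocompact subgroup of $\Isom(\Hy^n)$, that is not an algebraic limit
of geometrically finite groups. This group is structurally stable and not
locally rigid, yet it is geometrically infinite.
\end{cor}

The closest earlier result that we know is due to Battista~\cite{Bat}, who
proved that certain infinite cyclic covers of finite volume hyperbolic
manifolds of dimensions $4$ and $5$ are infinitesimally rigid. This rules out
a density theorem for {\it all} finitely generated groups in these two
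dimensions. However, his groups are not word-hyperbolic, so they have no convex
cocompact representations to begin with. Being rigid, they also fall outside
Sullivan's theorem.

In higher rank, Tsouvkas~\cite{Tso} showed that the analogues of both theorems
for Anosov representations into $\mathrm{SL}(m,\mathbb C)$ fail for large $m$.
The idea of constraining representations by amalgamating with rigid groups
appears there and in~\cite{CST}. It rests on lattices in $\mathrm{Sp}(k,1)$,
which are not available in real hyperbolic geometry.

Geometric infiniteness can also be forced on all discrete faithful
representations at once. By Thurston's hyperbolization theorem this never
happens in dimension three.

\begin{thm}\label{global}
For every $d$ there is a torsion-free word-hyperbolic group that is isomorphic
to a Kleinian group in $\Isom(\Hy^4)$, but is not isomorphic to a geometrically
finite subgroup of $\Isom(\Hy^m)$ for any $m\le d$. It is the fundamental group
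of a closed surface of genus two with finitely many annuli attached.
\end{thm}

One step of our proof follows a principle used by Belegradek~\cite{Bel}. A compact piece of
a geometric limit embeds in all late terms of the sequence. Hence whatever can
be read off from that piece is eventually constant along an algebraically
convergent sequence~\cite[8.6, 11.1]{Bel}. In~\cite{Bel} this is applied to
intersection numbers. We apply it to the absence of intersections between the
pieces of a combination theorem, which certifies discreteness.

A degenerate end is not compact, so the principle does not reach it directly.
We attach to a degenerate manifold finitely many compact pieces that
keep it from moving at all. These are made of chains of manifolds with totally
geodesic boundary, which are rigid by a theorem of Kerckhoff and
Storm~\cite{KS}. The resulting framework has joints with two positions each,
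and flipping the joints produces the convex cocompact representation.

Theorem~\ref{global} uses, as does~\cite[section 7]{Bel}, a finiteness property
of representation varieties, in our case the Noetherian property.
Our methods do not decide density or stability for free groups or closed
surface groups.

\paragraph{Outline of the paper.}
Section~\ref{S:ex} describes the groups from which everything is built.
Section~\ref{S:conv} deals with compact pieces under geometric convergence, and
section~\ref{S:comb} with gluing along them. In section~\ref{S:pin} we show how
to keep a subgroup from moving. Theorem~\ref{main}, of which
corollary~\ref{cor} is an immediate consequence, is proved in
section~\ref{S:main}. Theorem~\ref{global} is proved in section~\ref{S:global}.

\section{Examples}\label{S:ex}

Fix $n\ge 4$, and write $G=\Isom(\Hy^n)$, $S=\partial\Hy^n$ and
$X=\Hy^n\cup S$. Unless stated otherwise, a {\it sphere} is a round sphere of
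codimension one in $S$, and a {\it ball} is a closed round ball in $S$.

For a Kleinian group $\Gamma$ with limit set $\Lambda(\Gamma)$, set
$\Omega(\Gamma)=S\setminus\Lambda(\Gamma)$ and
$O(\Gamma)=X\setminus\Lambda(\Gamma)$. The group $\Gamma$ acts properly
discontinuously on $O(\Gamma)$, and is convex cocompact iff $O(\Gamma)/\Gamma$
is compact. A set $U$ is {\it precisely invariant} under a subgroup $J$ in
$\Gamma$ if $JU=U$ and $gU\cap U=\emptyset$ for all $g\in\Gamma\setminus J$.
We detect geometric infiniteness by the following consequence of the
thick--thin decomposition.

\begin{fact}\label{gf}(\cite{Bow})
A torsion-free geometrically finite group has finitely many conjugacy classes
of maximal parabolic subgroups, and finitely many conjugacy classes of
loxodromic elements with translation length below any given bound.
\end{fact}

\begin{ex}\label{lattice}{\bf (An arithmetic lattice)}
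Let $q=-\sqrt2\,x_0^2+x_1^2+\dots+x_n^2$, and let $L$ be a torsion-free subgroup
of finite index in $\mathrm{SO}_0(q,\mathbb Z[\sqrt2])$. This is a cocompact
lattice in $G$, so it has no parabolic elements.

A hyperplane is {\it rational} if it is defined over $\mathbb Q(\sqrt2)$. We use
the same word for its boundary sphere and for the balls that this sphere
bounds. Rational spheres are dense among all spheres. The stabilizer in $L$ of
a rational hyperplane acts cocompactly on it, and the $L$--orbit of the
hyperplane is locally finite.

A subset of $L$ is {\it separable} if it is closed in the profinite topology.
Convex cocompact subgroups of $L$ are separable~\cite{BHW}. By~\cite{Min} it
follows that $gA_1\cdots A_s$ is separable whenever $g\in L$ and
$A_1,\dots,A_s$ are convex cocompact subgroups of $L$.
\end{ex}

\begin{ex}\label{fiber}{\bf (Fiber groups)}
The stabilizer in $L$ of the coordinate subspace $\Hy^3$ is the fundamental
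group of a closed hyperbolic $3$--manifold, which virtually fibers over the
circle~\cite{Ago}. Thus $L$ contains a closed orientable surface group $F$ with
$\Lambda(F)=\partial\Hy^3$, and an element $t$ with
$\langle F,t\rangle=F\rtimes\langle t\rangle$. These properties persist if we
pass to a finite index subgroup of $F$ and a suitable power of $t$. So we may
assume that $F$ preserves a component $\Omega^+$ of $\Omega(F)$. (For $n>4$ there
is only one component.)

The stabilizer of the coordinate plane $\Hy^2$ is also a closed surface group.
Passing to finite index subgroups of equal genus, we may assume that there is a
faithful representation $\tau\colon F\to L$ whose image is convex cocompact and
has a round circle as its limit set.

If $f\in F$ is nontrivial, the elements $t^jft^{-j}$ are pairwise nonconjugate
in $F$. Indeed, the centralizer of $f$ in $F\rtimes\langle t\rangle$ is cyclic,
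and hence maps trivially to $\langle t\rangle$. So these elements all have the
same translation length, while by~\ref{gf} their $\tau$--images have unbounded
translation lengths.
\end{ex}

\begin{ex}\label{carpet}{\bf (Manifolds with totally geodesic boundary)}
Let $B$ be a rational ball and let $H$ be the hyperplane spanned by
$\partial B$. By separability there is a finite index subgroup $L'\le L$ such that
distinct $L'$--translates of $H$ are disjoint. Let $C$ be the closure of the
component of $\Hy^n\setminus L'H$ that is adjacent to $H$ on the side of $B$, and
let $A$ be the stabilizer of $C$ in $L'$. We call $(A,C)$ a {\it block} in $B$.

The quotient $C/A$ is a compact manifold with totally geodesic boundary. The
limit set $\Lambda(A)$ is obtained from $B$ by removing the interiors of pairwise
disjoint balls contained in $\Int B$.

Kerckhoff and Storm~\cite{KS} proved that the holonomy of a compact hyperbolic
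$n$--manifold with totally geodesic boundary is infinitesimally rigid if
$n\ge4$. Together with Weil's theorem~\cite{Wei} this gives the following.
If $A'\le A$ has finite index and $\sigma_k\in\Hom(A',G)$ converges to the
inclusion, then for large $k$ the representation $\sigma_k$ is conjugation by an
element $h_k\in G$, where $h_k\to1$.
\end{ex}

\begin{ex}\label{cusps}{\bf (A surface group with infinitely many cusps)}
This is a variation on a construction of Kapovich and Potyagailo~\cite{KP}. It is
used only in section~\ref{S:global}, and here $n=4$.

Let $\Delta$ be the figure eight knot group, acting on
$S=\mathbb R^3\cup\{\infty\}$ and preserving the upper half-space $\Hy^3$. Let
$\phi\colon\Delta\to\mathbb Z$ be given by the fibration. Its kernel $\Delta_0$ is a
once-punctured torus group. The stabilizer of the cusp $\infty$ is
$\langle c,u\rangle\cong\mathbb Z^2$, where $\phi(c)=0$ and $\phi(u)=1$. Let
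$B\subset\Hy^3$ be the maximal horoball at $\infty$. Its $\Delta$--translates have
disjoint interiors, and one of them, say $B'$, touches $B$ at a point
$p\in\Hy^3$.

Let $s$ and $s'$ be the reflections of $S$ in $\partial B$ and $\partial B'$. The
reflections in all the horospheres generate a free product $R$ of groups of
order two, and $\Theta=\langle\Delta,s\rangle$ equals $R\rtimes\Delta$. Extend
$\phi$ to $\Theta$ by $\phi(R)=0$. Since $\Delta_0$ permutes the horoballs
transitively with stabilizer $\langle c\rangle$, the kernel of $\phi$ is
$\Delta_0*_{\langle c\rangle}(\langle c\rangle\times\langle s\rangle)$. Its
orientation-preserving subgroup
$$\Sigma=\Delta_0*_{\langle c\rangle}s\Delta_0s$$
is a closed surface group of genus two, and it is normalized by $u$.

Take a small open neighborhood of $p$ that is disjoint from its
$\Delta$--translates and meets no third horoball. Removing $B\cup B'$ from it, we
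get an open set $N$ that is disjoint from all its nontrivial
$\Theta$--translates. In particular, $\Theta$ is discrete.

Now move $p$ to infinity. Then $\partial B$ and $\partial B'$ become parallel
planes, $\gamma=ss'$ becomes a translation, and $N$ contains all but a bounded
part of the slab between the planes. Let $D=\langle s,s'\rangle$. The closure of
$DN$ contains the open exterior $V$ of a round solid cylinder whose axis is
parallel to $\gamma$. Hence $V$ is precisely invariant under $D$ in $\Theta$. No
similarity moves $V$ off itself, so $D$ is the full stabilizer of $p$.

Choose an open half-space $H\subset V$, and a half-turn $\iota$ about a line in
$\partial H$ parallel to $\gamma$. Thus $\iota$ commutes with $\gamma$ and exchanges
the two sides of $\partial H$. Set $\gamma_j=u^j\gamma u^{-j}$ and $H_j=u^jH$.
If $f\in\Sigma$ and $u^{-i}fu^j\in D$, then applying $\phi$ gives $i=j$, and so
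$f\in\langle\gamma_j\rangle$. Applying this to $H$ and to $p$, we get:

(a) if $fH_j\cap H_i\ne\emptyset$ with $f\in\Sigma$, then $i=j$ and
$f\in\langle\gamma_j\rangle$;

(b) if $f\langle\gamma_j\rangle f^{-1}\cap\langle\gamma_i\rangle\neq 1$ with
$f\in\Sigma$, then $i=j$ and $f\in\langle\gamma_j\rangle$.
\end{ex}

\section{Compact pieces and geometric convergence}\label{S:conv}

In sections~\ref{S:conv}--\ref{S:main} all Kleinian groups are torsion-free.
We need two instances of the principle that compact pieces of a geometric limit
embed in the approximating manifolds. Both are standard, and the first goes back
to Scott~\cite{Sco}. We include proofs because our pieces, unlike those
in~\cite{Bel}, reach the boundary at infinity.

\begin{lem}\label{pieces}
Let $J\le E$ be convex cocompact groups, and let $W$ be a closed $J$--invariant
subset of $O(J)$ that is contained in $O(E)$.

{\rm(1)} If $J$ is separable in $E$, then $W$ is precisely invariant under $J$ in
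some finite index subgroup of $E$ containing $J$.

{\rm(2)} Suppose $W$ is precisely invariant under $J$ in $E$. Let
$\sigma_k\in\Hom(E,G)$ converge to the inclusion and agree with it on $J$. Then,
for large $k$, the representation $\sigma_k$ is faithful, $\sigma_k(E)$ is convex
cocompact, $W\subset O(\sigma_k(E))$, and $W$ is precisely invariant under $J$ in
$\sigma_k(E)$.
\end{lem}

\begin{proof}
Since $O(J)/J$ is compact, $W=JK$ for some compact set $K$. If an isometry $e$
satisfies $eW\cap W\neq\emptyset$, then some $e'\in JeJ$ satisfies
$e'K\cap K\ne\emptyset$. So precise invariance can be tested on $K$.

(1) Only finitely many $e\in E\setminus J$ have $eK\cap K\neq\emptyset$. Take a
finite index subgroup that contains $J$ and none of these.

(2) Fix a finite generating set of $E$ and a point $o\in\Hy^n$. The orbit map of
$E$ is a quasi-isometric embedding. By the local-to-global principle for
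quasigeodesics, for large $k$ the orbit maps of $\sigma_k$ are quasi-isometric
embeddings with uniform constants. Hence $\sigma_k$ is faithful and has convex
cocompact image.

We claim that if the word length of $e_k\in E$ tends to infinity, then
$\sigma_k(e_k)o$ accumulates only on $\Lambda(E)$. Pass to a subsequence so that
geodesic words for $e_k$ converge to an infinite geodesic word, and let $w_m$ be
its initial segments. The points $w_mo$ converge to some $\xi\in\Lambda(E)$. For
each $m$ and all large $k$, the segment from $o$ to $\sigma_k(e_k)o$ passes
uniformly close to $\sigma_k(w_m)o$, which tends to $w_mo$. Hence
$\sigma_k(e_k)o\to\xi$, as claimed.

It follows that the sets $\Lambda(\sigma_k(E))$ accumulate only on $\Lambda(E)$.
So $K$, and hence $W$, lies in $O(\sigma_k(E))$ for large $k$.

Suppose that, along a subsequence, $\sigma_k(e_k)K$ meets $K$ with $e_k\notin J$.
If $e_k$ takes some value $e$ infinitely often, then $eK$ meets $K$, contrary to
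the assumption. Otherwise we apply the claim to $e_k$ and $e_k^{-1}$. Along a further
subsequence, $\sigma_k(e_k)$ then converges to a point of $\Lambda(E)$ uniformly
on compact subsets of $O(E)$. Thus $\sigma_k(e_k)K$ eventually misses $K$, a
contradiction.
\end{proof}

\section{A combination theorem}\label{S:comb}

The following is a version of Maskit's first combination theorem~\cite{Mas}.

\begin{lem}\label{comb}
Let $\Gamma$ and $E$ be Kleinian groups with a common convex cocompact subgroup
$J$. Let $U$ and $W$ be closed subsets of $O(J)$ whose interiors are nonempty and
cover $O(J)$. Suppose that $U\subset O(\Gamma)$ is precisely invariant under $J$ in
$\Gamma$, and that $W\subset O(E)$ is precisely invariant under $J$ in $E$. Then

{\rm(1)} the natural map $\Gamma*_JE\to G$ is injective and its image $\Pi$ is
discrete;

{\rm(2)} $O(\Gamma)\setminus\Gamma U$ lies in $O(\Pi)$ and is precisely invariant
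under $\Gamma$ in $\Pi$;

{\rm(3)} if $\Gamma$ and $E$ are convex cocompact, so is $\Pi$.
\end{lem}

\begin{proof}
Set $U'=O(J)\setminus\Int W$ and $W'=O(J)\setminus\Int U$. These sets are compact
modulo $J$, and $U'\subset\Int U$, $W'\subset\Int W$. Hence the sets
$$P=O(\Gamma)\setminus\Gamma U'\subset W,\qquad Q=O(E)\setminus EW'\subset U$$
are open. Both contain $\Int U\cap\Int W$, which is nonempty because $O(J)$ is
connected.

For $g\in\Gamma\setminus J$ we have $gU\subset O(J)\setminus U\subset W'$.
Likewise $eW\subset U'$ for $e\in E\setminus J$. Apply the letters of a reduced word
$w\in\Gamma*_JE$ one at a time. We find that $wP\subset\Gamma U'$ if
$w\notin\Gamma$, and that $wQ\subset EW'$ if $w\notin E$. Thus $P$ and $Q$ are
precisely invariant in $\Gamma*_JE$ under $\Gamma$ and $E$, respectively. This
gives (1) and shows that $P\cup Q\subset O(\Pi)$, whence (2).

To prove (3), set $Y=\Pi(P\cup Q)$. Choose a closed $J$--invariant neighborhood
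$U_0\subset\Int U$ of $U'$ in $O(J)$, and let
$$P_0=O(\Gamma)\setminus\Gamma\Int U_0\subset P,\qquad
Q_0=O(E)\setminus E\bigl(O(J)\setminus U_0\bigr)\subset Q.$$
These sets are compact modulo $\Gamma$ and $E$, respectively. A point of
$P\setminus P_0$ has a translate in $U_0\cap\Int W\subset Q_0$. A point of
$Q\setminus Q_0$ has a translate in $\Int U\setminus U_0\subset P_0$. So $Y=\Pi K$
for a compact subset $K$ of the open set $Y$.

There is an $\epsilon>0$ such that $Y$ contains the hyperbolic $\epsilon$--ball
about each point of $K\cap\Hy^n$, and therefore about each point of
$Y\cap\Hy^n$. Hence $Y\supset\Hy^n$. Since $Y$ misses $\Lambda(\Pi)$, the convex hull
of $\Lambda(\Pi)$ is a closed subset of $Y$. So it is compact modulo $\Pi$.
\end{proof}

\section{Subgroups that cannot move}\label{S:pin}

\begin{dfn}
Let $A\le\Gamma\le G$, and let $\sigma_k\in\Hom(\Gamma,G)$ converge to the
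inclusion. We say that $\sigma_k$ is {\rm trivial on} $A$, with {\rm conjugators}
$h_k$, if $h_k\to1$ in $G$ and $\sigma_k|_A$ is conjugation by $h_k$ for all large
$k$. We say that $\Gamma$ {\rm pins} $A$ if every sequence in $\Hom(\Gamma,G)$ that
converges to the inclusion is trivial on $A$.
\end{dfn}

Call a Kleinian group {\it ample} if its limit set lies in no round sphere of
codimension two in $S$. An isometry that centralizes an ample group fixes its limit
set pointwise. So the centralizer has order at most two.

\begin{lem}\label{chain}
Let $\sigma_k\in\Hom(\Gamma,G)$ converge to the inclusion, and suppose that it is
trivial on $A$ and on $A'$, with conjugators $h_k$ and $h_k'$.

{\rm(1)} If $A\cap A'$ is ample, then $h_k=h_k'$ for large $k$.

{\rm(2)} If $A$ is ample, $A'=\gamma A\gamma^{-1}$ with $\gamma\in\Gamma$, and
$h_k=h_k'$, then $\sigma_k(\gamma)=h_k\gamma h_k^{-1}$ for large $k$.
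\end{lem}

\begin{proof}
In (1) the element $h_k^{-1}h_k'$ centralizes $A\cap A'$. In (2) the element
$\gamma^{-1}h_k^{-1}\sigma_k(\gamma)h_k$ centralizes $A$. Each of these sequences
lies in a finite group and tends to $1$.
\end{proof}

Two balls {\it cross} if their boundaries meet in a round sphere of codimension two.

\begin{lem}\label{cross}
Let $(A,C)$ and $(A',C')$ be blocks in rational balls $B$ and $B'$ that cross. Then
$C\cap C'\ne\emptyset$, and $A\cap A'$ is ample.
\end{lem}

\begin{proof}
The hyperplanes spanned by $\partial B$ and $\partial B'$ intersect, and they lie in
$C$ and $C'$, respectively. Let $T=\partial B\cap\partial B'$. Since $A$ and $A'$ are
convex cocompact subgroups of the discrete group $L$, we have
$\Lambda(A\cap A')=\Lambda(A)\cap\Lambda(A')$ by~\cite{SS}. This set contains $T$.

It remains to find one more point in it. The open cap $\partial B\cap\Int B'$ is
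connected and lies in $\Lambda(A)$. If it missed $\Lambda(A')$, it would lie in one of
the balls removed from $B'$ in~\ref{carpet}. That ball would then contain
$T\subset\partial B'$, which is impossible.
\end{proof}

The next proposition is the main step. It pins a group by means of a larger group
whose additional limit points all lie close to a prescribed connected set.

\begin{prop}\label{pin}
Let $J\le L$ be convex cocompact, and let $c\subset\Omega(J)$ be nonempty, connected
and $J$--invariant. Let $W$ be a closed $J$--invariant subset of $O(J)$ that misses
$c$. Then there is a convex cocompact group $E$ with $J\le E\le L$ such that

{\rm(1)} $W$ lies in $O(E)$ and is precisely invariant under $J$ in $E$, and

{\rm(2)} $E$ pins $J$.
\end{prop}

\begin{proof}
We first place blocks along $c$. Let $V$ be the component of
$\Omega(J)\setminus W$ that contains $c$. It is open and $J$--invariant. The space of
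balls in $V$ is connected, and crossing generates an equivalence relation on it with
open classes. So any two balls in $V$ are joined by a finite chain of balls in $V$ in
which consecutive balls cross. After a small perturbation the intermediate balls are
rational.

Fix a rational ball $B_0\subset V$ and a block $(A_0,C_0)$ in it. For each element
$\gamma$ of a finite generating set of $J$, join $B_0$ to $\gamma B_0$ by such a chain.
Put the block $(\gamma A_0\gamma^{-1},\gamma C_0)$ in the last ball, and arbitrary
blocks in the intermediate ones. Altogether we get finitely many balls $B_i$ with
blocks $(A_i,C_i)$. By~\ref{cross} the union $\bigcup_iC_i$ is connected, and it meets
its image under each generator. Hence $Y=J\bigl(\bigcup_iC_i\bigr)$ is connected.

Next we separate $Y$ from $W\cap S$ by hyperplanes. The set $J\bigl(\bigcup_iB_i\bigr)$
is closed in $\Omega(J)$ and misses $W$, while $W\cap S$ is compact modulo $J$. So there
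are finitely many rational balls $P_l\subset\Omega(J)$, disjoint from
$J\bigl(\bigcup_iB_i\bigr)$, such that the $J$--translates of their interiors cover
$W\cap S$. Let $H_l$ be the hyperplane spanned by $\partial P_l$, and set
$$\mathcal S=\{g\in L: gH_l\cap C_i\neq\emptyset\ \text{for some } i,l\}.$$
Since $C_i/A_i$ is compact and the orbit $LH_l$ is locally finite, $\mathcal S$ is a
finite union of double cosets $A_i\,g\Stab_L(H_l)$. By~\ref{lattice} the set
$\mathcal SJ$ is separable. It does not contain $1$, because for $j\in J$ the balls
$jP_l$ and $B_i$ are disjoint, and so $jH_l$ misses $C_i$.

Choose a normal subgroup $L_0$ of finite index in $L$ that misses $\mathcal SJ$. Then
the subgroup $L_1=L_0J$ misses $\mathcal S$. Since $J\le L_1$, no $L_1$--translate of any
$H_l$ meets $Y$.

These translates form a locally finite family of hyperplanes. Let $Z$ be the closure of
the complementary region that contains $Y$, and let $E_0$ be the stabilizer of $Z$ in
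$L_1$. The set $Z$ is convex, and $Z/E_0$ is compact because $\Hy^n/L_1$ is. So $E_0$ is
convex cocompact. It contains $J$, which preserves $Y$, and it contains each
$A_i\cap L_1$, which preserves $C_i\subset Y$.

For $j\in J$, the set $Y$ lies on the side of $jH_l$ away from $jP_l$, and hence so does
$Z$. Thus $\Lambda(E_0)$ misses the interiors of the balls $jP_l$, and
$W\subset O(E_0)$. By~\ref{lattice} and~\ref{pieces}(1), some finite index subgroup
$E\le E_0$ containing $J$ satisfies (1).

Finally, let $\sigma_k\in\Hom(E,G)$ converge to the inclusion. Each $A_i\cap E$ has finite
index in $A_i$, so $\sigma_k$ is trivial on it by~\ref{carpet}. Ampleness passes to
subgroups of finite index. So~\ref{cross} and~\ref{chain}(1) show that, for large $k$, the
conjugators of all the groups $A_i\cap E$ coincide; call them $h_k$. For each generator
$\gamma$, both $A_0\cap E$ and $\gamma(A_0\cap E)\gamma^{-1}$ are among these groups.
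By~\ref{chain}(2) we get $\sigma_k(\gamma)=h_k\gamma h_k^{-1}$ for large $k$. This proves (2).
\end{proof}

\section{The Main theorem}\label{S:main}

Let $F$, $t$, $\tau$ and $\Omega^+$ be as in~\ref{fiber}. We enlarge $F$ to a group whose
inclusion is locally determined by finitely many Schottky subgroups, although these
subgroups cannot tell it from a convex cocompact representation.

\begin{lem}\label{refl}
Every element of $L$ is a nonempty product of reflections in rational spheres that meet
$\Omega^+$.
\end{lem}

\begin{proof}
By the Cartan--Dieudonn\'e theorem, the element is a product of reflections in
nonisotropic vectors defined over $\mathbb Q(\sqrt2)$. Up to sign, the reflection in a
timelike vector is the product of the reflections in an orthogonal basis of its
orthogonal complement. Hence, as an isometry of $\Hy^n$, the element is a product of
reflections in rational spheres.

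Suppose the sphere of one factor $r$ misses $\Omega^+$. Let $r'$ be the reflection in the
boundary of a rational ball contained in $\Omega^+$, and write $r=r'(r'rr')r'$. The sphere
of $r'rr'$ lies inside that ball. An empty product can be replaced by $r'r'$.
\end{proof}

\begin{prop}\label{frame}
There exist a finitely generated group $\Gamma$ with $F\le\Gamma\le L$, an
orientation-preserving faithful representation $\rho'\colon\Gamma\to G$ that extends $\tau$
and has convex cocompact image, and finitely many convex cocompact subgroups
$J_e\le\Gamma$ and elements $g_e\in G$, such that

{\rm(1)} $\rho'$ is conjugation by $g_e$ on $J_e$;

{\rm(2)} $\Omega(\Gamma)\cap g_e^{-1}\Omega(\rho'(\Gamma))$ has a $J_e$--invariant component
$\Omega_e$;

{\rm(3)} if a sequence in $\Hom(\Gamma,G)$ converges to the inclusion and is trivial on every
$J_e$, then it is trivial on $\Gamma$.
\end{prop}

\begin{proof}
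{\it Step 1: the joints.} For each $x$ in a finite generating set of $F$, use~\ref{refl} to
write
$$\tau(x)=r_{x,1}\cdots r_{x,m(x)}\,x,$$
where $r_{x,i}$ is the reflection in a rational sphere $S_{x,i}$ that meets $\Omega^+$. Set
$g_{x,i}=r_{x,1}\cdots r_{x,i}$ for $0\le i\le m(x)$. Also let $S_0$ be any rational sphere that
meets $\Omega^+$, and set $g_0=1$. A {\it joint} $v$ is either the symbol $0$ or a pair $(x,i)$
with $1\le i\le m(x)$.

For each joint choose a point $p_v\in S_v\cap\Omega^+$. We require that the points $p_v$ lie in
distinct $F$--orbits, and that the points $g_vp_v$ lie in distinct $\tau(F)$--orbits in
$\Omega(\tau(F))$. This is possible because $\dim S_v\ge2$, and each choice only has to avoid a
circle and a countable set. Let $\mathcal P$ be the union of the orbits $Fp_v$, and let
$\mathcal P'$ be the union of the orbits $\tau(F)g_vp_v$.

An {\it edge} $e$ is a pair $(x,i)$ with $0\le i\le m(x)$, and we set $g_e=g_{x,i}$. Its
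{\it ends} are $p_{x,i}$ and $p_{x,i+1}$, where $p_{x,0}=p_0$ and $p_{x,m(x)+1}=xp_0$. Both ends
lie in $\mathcal P\cap g_e^{-1}\mathcal P'$, because $r_{x,i+1}$ fixes $p_{x,i+1}$ for $i<m(x)$,
and $g_{x,m(x)}x=\tau(x)$. Join the ends by an arc
$$a_e\subset\Omega^+\cap g_e^{-1}\Omega(\tau(F))$$
that contains no other point of $\mathcal P\cup g_e^{-1}\mathcal P'$. Such an arc exists since
a circle and a countable set do not separate $\Omega^+$, which has dimension at least three.

{\it Step 2: the groups.} Choose a small ball $D_v\subset\Omega^+$ around $p_v$, with boundary
orthogonal to $S_v$. Let $\mathcal D$ be the family of balls $fD_v$, and let $\mathcal D'$ be the
family of balls $\tau(f)g_vD_v$, where $f\in F$. By proper discontinuity we can take the $D_v$ so
small that
\begin{itemize}
\item $\mathcal D$ and $\mathcal D'$ are disjoint families in $\Omega(F)$ and $\Omega(\tau(F))$,
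respectively, and
\item for each edge $e$, the union of $a_e$ and the two balls of $\mathcal D$ at its ends meets
no other ball of $\mathcal D$ or of $g_e^{-1}\mathcal D'$.
\end{itemize}
Note that the two balls at the ends of $e$ belong to both $\mathcal D$ and $g_e^{-1}\mathcal D'$,
since $r_{x,i}$ preserves $D_{x,i}$.

The fixed point pairs of loxodromic elements of $\Stab_L(S_v)$ are dense in $S_v\times S_v$.
Taking high powers of suitable elements, we find an ample classical Schottky group
$K_v\le\Stab_L(S_v)$ whose defining balls are disjoint, lie in $\Int D_v$, and have boundaries
orthogonal to $S_v$. The reflection in $S_v$ centralizes $K_v$ and preserves each defining ball.

Let $\Gamma\le L$ be generated by $F$ and all the $K_v$. By Klein's combination theorem, $\Gamma$
is the free product of these groups, and $\Omega(\Gamma)$ contains the complement in $\Omega(F)$
of the $F$--translates of the open defining balls. Define $\rho'$ to be $\tau$ on $F$ and
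conjugation by $g_v$ on $K_v$. Klein's theorem, applied to $\mathcal D'$, shows that $\rho'$ is
faithful and has convex cocompact image. It also gives the corresponding subset of
$\Omega(\rho'(\Gamma))$.

Set $K_{x,0}=K_0$ and $K_{x,m(x)+1}=xK_0x^{-1}$. For an edge $e=(x,i)$, let $J_e$ be the Schottky
group generated by $K_{x,i}$ and $K_{x,i+1}$.

{\it Step 3: the three properties.} By definition $\rho'$ is conjugation by $g_e$ on $K_{x,i}$.
If $i<m(x)$, the same holds on $K_{x,i+1}$, because $r_{x,i+1}$ centralizes this group. If
$i=m(x)$, it holds on $xK_0x^{-1}$ because $\tau(x)=g_ex$. This proves (1).

Take a small connected open neighborhood of the union of $a_e$ and the two balls at its ends, and
remove the interiors of the defining balls of $J_e$. What remains is connected. By Step 2 it lies in
$\Omega(\Gamma)\cap g_e^{-1}\Omega(\rho'(\Gamma))$, and it meets its image under each Schottky
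generator of $J_e$. This intersection of domains is $J_e$--invariant by (1), so (2) follows.

Let $\sigma_k$ be as in (3). The groups $J_{x,i-1}$ and $J_{x,i}$ share the ample group $K_{x,i}$,
and all the groups $J_{x,0}$ contain $K_0$. By~\ref{chain}(1), for large $k$ all the $J_e$ have the
same conjugators $h_k$. These serve for every $K_v$ and for every $xK_0x^{-1}$.
By~\ref{chain}(2), $\sigma_k(x)=h_kxh_k^{-1}$ for each generator $x$ of $F$ and all large $k$. This
proves (3).
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}]
Take $\Gamma$, $\rho'$, $J_e$, $g_e$ and $\Omega_e$ from~\ref{frame}. In each manifold
$\Omega_e/J_e$ choose a finite graph whose preimage $c_e\subset\Omega_e$ is connected. The inclusion
and the map $g_e$ induce local diffeomorphisms
$$\Omega_e/J_e\to\Omega(\Gamma)/\Gamma,\qquad
\Omega_e/J_e\to\Omega(\rho'(\Gamma))/\rho'(\Gamma).$$
These manifolds have dimension $n-1\ge3$. So, after a small perturbation, the disjoint union of the
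graphs embeds in each of the two targets.

A local homeomorphism that is injective on a compact set is injective near it. Hence $c_e$ has a
closed $J_e$--invariant neighborhood $U_e$ in $O(J_e)$ such that
\begin{itemize}
\item[$(*)$] $U_e$ lies in $O(\Gamma)$ and is precisely invariant under $J_e$ in $\Gamma$, and the
sets $\Gamma U_e$ are pairwise disjoint; the same holds for the sets $g_eU_e$ and the groups
$\rho'(J_e)\le\rho'(\Gamma)$.
\end{itemize}
Let $W_e$ be the complement in $O(J_e)$ of an open $J_e$--invariant neighborhood of $c_e$ whose
closure in $O(J_e)$ lies in $\Int U_e$. Apply~\ref{pin} to $J_e$, $c_e$ and $W_e$, and let $E_e\le L$
be the resulting group.

To ensure that $\rho$ can be deformed, we add one more index $e=\bullet$, with $J_\bullet=1$. Choose a
small closed half-space $U_\bullet\subset X$ and an element $g_\bullet\in G$ so that $(*)$ still
holds. Let $W_\bullet$ be the complement of an open half-space whose closure lies in
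$\Int U_\bullet$. Let $E_\bullet$ be generated by a high power of an element of $L$ whose two fixed
points lie outside $W_\bullet$. Then $W_\bullet\subset O(E_\bullet)$ is disjoint from its nontrivial
$E_\bullet$--translates.

Let $\pi$ be obtained from $\Gamma$ by amalgamating each $E_e$ along $J_e$. Let $\rho\colon\pi\to L$ be
the inclusion on $\Gamma$ and on each $E_e$. Extend $\rho'$ to $\pi$ by letting it be conjugation by
$g_e$ on $E_e$; this is consistent by~\ref{frame}(1).

Apply~\ref{comb} once for each index $e$. By $(*)$ and~\ref{comb}(2), the hypotheses on the remaining
sets $U_e$ survive each application. We conclude that $\rho$ is faithful. The same argument with
$g_eU_e$ and $g_eW_e$ shows that $\rho'$ is faithful and has convex cocompact image. In particular,
$\pi$ is torsion-free and word-hyperbolic. This proves (1).

The group $\rho(\pi)$ lies in $L$, so it is discrete and has no parabolic elements. It contains a
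finite index subgroup of the group of a block. Hence its limit set lies in no sphere, and it is
Zariski dense. Since $E_\bullet$ is a free factor of $\pi$, the translation length of its generator can
be varied, so $\rho$ is not locally rigid. This proves (2).

To prove (3), let $\sigma_k\in\Hom(\pi,G)$ converge to $\rho$. Since $E_e$ pins $J_e$, the sequence is
trivial on every $J_e$. By~\ref{frame}(3) it is trivial on $\Gamma$. After conjugating by elements that
tend to $1$, we may assume that $\sigma_k$ is the inclusion on $\Gamma$.

Now~\ref{pieces}(2) applies to each $E_e$. For large $k$, the representation $\sigma_k$ is discrete and
faithful on $E_e$, and $W_e\subset O(\sigma_k(E_e))$ is precisely invariant under $J_e$ in
$\sigma_k(E_e)$. The group $\Gamma$ and the sets $U_e$ have not changed. So~\ref{comb} shows, as before,
that $\sigma_k$ is discrete and faithful.

Finally, fix a nontrivial $f\in F$. By~\ref{fiber} the elements $\rho'(t^jft^{-j})=\tau(t^jft^{-j})$
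have unbounded translation lengths. So the elements $t^jft^{-j}$ of $F$ represent infinitely many
conjugacy classes in $\pi$. Their $\sigma_k$--images are loxodromic and all have the translation length
of $f$. By~\ref{gf}, $\sigma_k(\pi)$ is geometrically infinite for large $k$. Since the sequence
$\sigma_k$ was arbitrary, (3) follows.
\end{proof}

\section{Groups without geometrically finite representations}\label{S:global}

We use the notation of~\ref{cusps}. For a positive integer $N$, set
$$\pi_N=\langle\,\Sigma,\ b_1,\dots,b_N\mid
b_j\gamma_jb_j^{-1}=\gamma_{-2j},\ \ 1\le j\le N\,\rangle.$$
This is the fundamental group of a surface of genus two with $N$ annuli attached.

\begin{prop}\label{hnn}
The group $\pi_N$ is torsion-free, word-hyperbolic, and isomorphic to a Kleinian group in
$\Isom(\Hy^4)$. If $i\neq i'$ and $|i|,|i'|>2N$, then no nontrivial power of $\gamma_i$ is conjugate in
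$\pi_N$ to a power of $\gamma_{i'}$.
\end{prop}

\begin{proof}
As a multiple HNN--extension of $\Sigma$, the group is torsion-free. The $2N$ indices $j$, $-2j$ are
distinct, so by~\ref{cusps}(b) the associated cyclic subgroups form a malnormal family in $\Sigma$. An
extension of a word-hyperbolic group along such a family is word-hyperbolic, by the Bestvina--Feighn
combination theorem~\cite{BF}.

If $|i|>2N$, then by~\ref{cusps}(b) a nontrivial power of $\gamma_i$ fixes only one vertex of the
Bass--Serre tree, namely the vertex stabilized by $\Sigma$. So an element conjugating it to a power of
$\gamma_{i'}$ lies in $\Sigma$, and~\ref{cusps}(b) gives $i=i'$.

Send $b_j$ to $u^{-2j}\iota u^{-j}$. This isometry conjugates $\gamma_j$ to $\gamma_{-2j}$. It maps the
exterior of $H_j$ onto $H_{-2j}$, and its inverse maps the exterior of $H_{-2j}$ onto $H_j$. Let $w$ be a
reduced word that contains a stable letter, and apply its letters one at a time to $H_0$.
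By~\ref{cusps}(a) and reducedness, each letter $b_j$ is applied to a set disjoint from $H_j$, and each
letter $b_j^{-1}$ to a set disjoint from $H_{-2j}$. Hence $wH_0$ lies in a $\Sigma$--translate of some
$H_i$ with $i\neq0$, and so it misses $H_0$. Since $\Sigma$ is discrete, the representation is discrete
and faithful.
\end{proof}

The next proposition says that finitely many of the relations already have the effect of all of them.

\begin{prop}\label{noether}
For every $d$ there is an $N$ such that, for every representation
$\sigma\colon\pi_N\to\mathrm{GL}(d+1,\mathbb C)$ and every integer $j$, the matrices $\sigma(\gamma_j)$
and $\sigma(\gamma_{-2j})$ have the same characteristic polynomial.
\end{prop}

\begin{proof}
Let $\psi$ be the automorphism of $\Sigma$ given by conjugation by $u$, so that
$\gamma_j=\psi^j(\gamma)$. Let $\mathcal R$ be the affine variety
$\Hom(\Sigma,\mathrm{GL}(d+1,\mathbb C))$. Consider the automorphism
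$$T(\alpha,\beta)=(\alpha\circ\psi,\ \beta\circ\psi^{-2})$$
of $\mathcal R\times\mathcal R$. Let $Z$ be the Zariski closed set of pairs for which $\alpha(\gamma)$
and $\beta(\gamma)$ have the same characteristic polynomial.

The closed sets $Z_N=\bigcap_{j=1}^NT^{-j}Z$ decrease, so $Z_N=Z_{N+1}$ for some $N$. Then
$TZ_N=TZ_{N+1}\subset Z_N$. The decreasing sequence of closed sets $T^iZ_N$ also stabilizes. Since $T$ is
invertible, this gives $TZ_N=Z_N$. Hence $T^jZ_N=TZ_N\subset Z$ for every integer $j$.

If $\sigma$ is a representation of $\pi_N$, the defining relations show that
$(\sigma|_\Sigma,\sigma|_\Sigma)\in Z_N$. The proposition follows.
\end{proof}

\begin{proof}[Proof of theorem~\ref{global}]
Take $N$ from~\ref{noether}. In view of~\ref{hnn}, it remains to rule out a discrete faithful
representation $\sigma\colon\pi_N\to\Isom(\Hy^m)$ with geometrically finite image, where $m\le d$.

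Regard $\Isom(\Hy^m)$ as a subgroup of $\mathrm{O}(d,1)$. By~\ref{noether}, the images of
$$\gamma_1,\ \gamma_{-2},\ \gamma_4,\ \gamma_{-8},\ \dots$$
have the same eigenvalues, and therefore the same translation length $\ell$. Discard the terms $\gamma_i$
with $|i|\le2N$. By~\ref{hnn}, no two of the remaining elements have conjugate nontrivial powers.

If $\ell>0$, this contradicts~\ref{gf}. If $\ell=0$, all these elements are parabolic. A maximal parabolic
subgroup of $\sigma(\pi_N)$ is virtually abelian, and hence cyclic, because $\pi_N$ is torsion-free and
word-hyperbolic. So there are infinitely many conjugacy classes of maximal parabolic subgroups, which again
contradicts~\ref{gf}.
\end{proof}

\end{document}
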